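\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=2.3cm,top=2.1cm,right=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Lk}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\title[Distance weights and quasiconformal Jacobians]{Distance weights and the undecidability of the quasiconformal Jacobian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

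\begin{document}

\begin{abstract}
David and Semmes asked which weights on $\R^n$ are comparable to the Jacobian of a quasiconformal map. We prove that for $n\ge4$ this question is algorithmically undecidable. This is so even for the weights $\dist(\cdot,E)^\alpha$, where $\alpha>0$ is fixed and $E$ is a totally disconnected graph-directed self-similar set given by finitely many integers. All these weights are strong $A_\infty$. For $n=3$ and $n\ge5$, we also characterize the porous sets $E$ for which all positive powers of $\dist(\cdot,E)$ are comparable to quasiconformal Jacobians: every weak tangent of $E$ must be totally disconnected and tamely embedded.
\end{abstract}

\maketitle

\section{Introduction and main results}

Jacobians of quasiconformal maps are among the basic examples of Muckenhoupt weights. Gehring \cite{Ge} proved that they belong to $A_\infty$, and David and Semmes \cite{DS} isolated a further property that they enjoy, the \emph{strong $A_\infty$} condition. David and Semmes also asked for a description of the weights $w$ for which there are a quasiconformal map $f:\R^n\to\R^n$ and a constant $C\ge1$ with
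\[
C^{-1}w\le J_f\le Cw\quad\text{almost everywhere.}
\]
We will call such a weight a \emph{quasiconformal Jacobian}. For a strong $A_\infty$ weight, the question is whether the conformal deformation of $\R^n$ by $w$ is bi-Lipschitz equivalent to $\R^n$; see \cite{BHS1}. Semmes \cite{Se} and Laakso \cite{La} showed that the strong $A_\infty$ condition is not sufficient, and Bishop \cite{Bi} showed the same for $A_1$. Sufficient conditions in terms of potentials are due to Bonk, Heinonen, and Saksman \cite{BHS1,BHS2}, Kovalev and Maldonado \cite{KM}, and Kovalev, Maldonado, and Wu \cite{KMW}.

\smallskip

We study this problem for the weights
\[
w_{\alpha,E}(x)=\dist(x,E)^{\alpha},\qquad x\in\R^n,
\]
where $E\subset\R^n$ is closed and nonempty. The Muckenhoupt properties of these weights are by now well understood. Some negative power of the distance is in $A_1$ exactly when $E$ is weakly porous, by Anderson, Lehrb\"ack, Mudarra, and V\"ah\"akangas \cite{ALMV}. Mudarra \cite{Mu} found the corresponding theorem in doubling metric measure spaces, and this is our starting point. The classes $A_p$ with $p>1$ were characterized by G\'omez Vargas \cite{GV} and by Pasquariello and Uriarte-Tuero \cite{PU}. Moreover, Semmes \cite[Section 4]{Se} proved that positive powers of the distance to a uniformly disconnected set are strong $A_\infty$ weights. The goal of this paper is to find out whether quasiconformal Jacobians can be added to this list.

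Our main result is that, in dimensions four and higher, no effective criterion exists, even for very regular sets. A \emph{digit system} in $\R^n$ consists of an integer $b\ge2$ and finite sets $D_{ij}\subset\Z^n$, $1\le i,j\le N$, with $\bigcup_jD_{ij}\neq\emptyset$ for each $i$. There are unique nonempty compact sets $E_1,\dots,E_N$ with
\begin{equation}\label{digit}
E_i=\bigcup_{j=1}^N\ \bigcup_{d\in D_{ij}}\frac{E_j+d}{b},\qquad i=1,\dots,N;
\end{equation}
see \cite{MW}. We call $E_1$ the \emph{limit set}, and we say that the system is \emph{separated} if the unions in \eqref{digit} are disjoint.

\begin{theorem}\label{main}
Let $n\ge4$ and $\alpha>0$. There is no algorithm that decides, for a given separated digit system in $\R^n$ with limit set $E$, whether $\dist(\cdot,E)^\alpha$ is a quasiconformal Jacobian.
\end{theorem}

The limit set of a separated system is uniformly disconnected and porous, so that all the weights in this theorem are strong $A_\infty$. Their $A_p$ classes are also explicit: $w_{\alpha,E}\in A_p$ if and only if $\alpha<(p-1)(n-\dim_AE)$, by \cite{DILTV}, and the Assouad dimension $\dim_AE$ can be read off from the matrix $(\#D_{ij})$. Thus the undecidability does not come from any irregularity of the weight. Note also that $\alpha$ may be arbitrarily small.

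\smallskip

Our second result identifies the geometric property that is responsible. We say that a closed set $F\subset\R^n$ is \emph{negligible for discs} if every continuous map of the closed $2$-disc into $\R^n$ is a uniform limit of continuous maps into $\R^n\setminus F$. For Cantor sets and $n\neq4$, this is the classical criterion for tameness. A \emph{weak tangent} of $E$ is a limit of rescaled copies of $E$; see Section \ref{s:prelim}.

\begin{theorem}\label{char}
Let $n=3$ or $n\ge5$, and let $E\subset\R^n$ be a nonempty closed porous set. The following statements are equivalent:
\begin{enumerate}[label=\normalfont{(\Alph*)}]
\item $w_{\alpha,E}$ is a quasiconformal Jacobian for every $\alpha>0$.
\item $w_{\alpha,E}$ is a quasiconformal Jacobian for some $\alpha\ge n(n-1)$.
\item Every weak tangent of $E$ is totally disconnected and negligible for discs.
\end{enumerate}
\end{theorem}

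The proof is given in Sections \ref{s:necessity} and \ref{s:construction}. Semmes's counterexample in $\R^3$ uses the distance to Antoine's necklace, and it rests on the fact that the necklace is not negligible for discs. Theorem \ref{char} says that, for uniformly disconnected sets, there is no other obstruction. Related uniformization results for uniformly disconnected sets were obtained by MacManus \cite{Mac} in the plane, and by Vellis \cite{Ve} after adding one dimension.

\begin{corollary}\label{cor}
Let $n=3$ or $n\ge5$. If $E\subset\R^n$ is nonempty, closed and uniformly disconnected, and $\dim_AE<n-2$, then $w_{\alpha,E}$ is a quasiconformal Jacobian for every $\alpha>0$.
\end{corollary}

Theorem \ref{main} is a consequence of the following more precise statement, proved in Section \ref{s:proof}. Together with Corollary \ref{cor}, it shows that for $n\ge5$ the undecidability begins exactly at the dimension $n-2$.

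\begin{theorem}\label{dichotomy}
Let $n\ge4$, let $\varepsilon>0$ be rational, and let $\Gamma_0$ be a finitely presented group. There is an algorithm that assigns to each word $u$ in the generators of $\Gamma_0$ a separated digit system in $\R^n$, whose limit set $E_u$ has Hausdorff dimension at most $n-2+\varepsilon$ and satisfies the following.
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item If $u=1$ in $\Gamma_0$, then $w_{\alpha,E_u}$ is a quasiconformal Jacobian for every $\alpha>0$.
\item If $u\neq1$ in $\Gamma_0$, then $E_u$ is not negligible for discs, and $w_{\alpha,E_u}$ is not a quasiconformal Jacobian for any $\alpha>n\varepsilon/(n-2)$.
\end{enumerate}
\end{theorem}

We do not know whether Theorem \ref{main} holds for $n=2$ or $n=3$, or whether Theorem \ref{char} holds for $n=4$.

\smallskip

Let us describe the construction of $E_u$. It is an intersection of nested \emph{tubes}, that is, of neighborhoods $\Sigma\times\D$ of closed submanifolds $\Sigma$ of codimension two. We alternate two operations. The first places inside a tube a thinner one, in whose complement the meridian of the original tube is contractible exactly when $u=1$. The second replaces a tube by many small tubes that are linked to each other. The main difficulty is that the first operation produces tubes of complicated topology and geometry, while a digit system allows only finitely many shapes. This is overcome in Proposition \ref{subdivision}, which shows that one finite list of shapes, depending only on $n$, suffices for subdividing every tube.

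Several ideas come from earlier work. The obstruction in (ii) is that of Semmes \cite{Se}. Doubling a submanifold along a hypersurface is the method of Daverman and Edwards \cite{DE}, which goes back to Antoine and Blankinship \cite{Bl}. Blankinship also used homomorphisms to certify wildness, and a geometrically self-similar version of his necklace in $\R^4$ was built by Pankka and Wu \cite{PW}. Imposing relations by attaching handles is standard in higher dimensional knot theory \cite{Bo,Si}, where other undecidable problems were found in \cite{GGS,NW}.

\smallskip

The paper is organized as follows. Section \ref{s:prelim} contains the facts about quasiconformal maps and tame sets that we need. In Section \ref{s:necessity} we derive the necessary conditions, and in Section \ref{s:construction} we construct the quasiconformal maps. Section \ref{s:tubes} is devoted to the subdivision of tubes, and Section \ref{s:word} to the tube that depends on $u$. The pieces are put together in Section \ref{s:proof}.

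\section{Preliminary concepts and tame sets}\label{s:prelim}

Throughout, $n\ge3$. We write $B(x,r)$ for open balls, $\B_t$ for the closed ball of radius $t$ centered at $0\in\R^n$, and $\D$ for the closed unit disc in $\R^2$. A \emph{smooth ball} is the image of $\B_2$ under a smooth embedding. The set $E$ is \emph{porous} if there is $c>0$ such that every ball $B(x,r)$ contains a ball of radius $cr$ disjoint from $E$. An \emph{$r$-chain} is a finite sequence in which consecutive points are at distance at most $r$. The set $E$ is \emph{uniformly disconnected} if there is $\Lambda$ such that every $r$-chain in $E$ has diameter at most $\Lambda r$, for all $r>0$.

A closed set $F$ is a \emph{weak tangent} of $E$ if there are $x_k\in E$ and $r_k>0$ such that the distance functions of the sets $(E-x_k)/r_k$ converge locally uniformly to that of $F$. Every sequence of such rescalings has a convergent subsequence. Porosity and uniform disconnectedness are inherited by weak tangents.

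We use two standard properties of $K$-quasiconformal maps of $\R^n$; see \cite{Va}.
\begin{enumerate}[label=(Q\arabic*)]
\item $|f(x)-f(y)|^n$ is comparable to $\int_{B(x,|x-y|)}J_f$, with constants depending on $n$ and $K$.
\item If $f_k(0)=0$ and $\int_{B(0,1)}J_{f_k}$ is bounded away from $0$ and $\infty$, then a subsequence converges locally uniformly to a quasiconformal map $f$, and $\int_BJ_{f_k}\to\int_BJ_f$ for every ball $B$.
\end{enumerate}

Negligibility for discs passes to closed subsets and is invariant under homeomorphisms of $\R^n$. The following sufficient condition is well known.

\begin{lemma}\label{null}
A closed set $F\subset\R^n$ with $\Hm^{n-2}(F)=0$ is negligible for discs.
\end{lemma}

\begin{proof}
It suffices to approximate a smooth map $\varphi:\D\to\R^n$. The set $\{y-\varphi(\zeta):y\in F,\ \zeta\in\D\}$ is a Lipschitz image of $F\times\D$, and $\Hm^n(F\times\D)=0$. Hence $\varphi+v$ misses $F$ for almost every $v\in\R^n$.
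\end{proof}

The next statement combines classical theorems. It is the only place where we need $n\neq4$.

\begin{proposition}\label{taming}
Let $n=3$ or $n\ge5$, and let $C\subset\R^n$ be compact, totally disconnected and negligible for discs. Then every open set $U\supset C$ contains finitely many disjoint smooth balls whose interiors cover $C$.
\end{proposition}

\begin{proof}
We may assume that $C$ is a Cantor set. Indeed, at each isolated point we can add a sufficiently small Cantor set of zero length. The result is negligible for discs by Lemma \ref{null} and Baire's theorem in the space of continuous maps $\D\to\R^n$.

Negligibility implies that $\R^n\setminus C$ is uniformly locally simply connected. By the theorems of Bing \cite{Bing} for $n=3$ and McMillan \cite{Mc} for $n\ge5$, a Cantor set with this property is carried into a line by a homeomorphism of $\R^n$. Therefore $C$ is covered by finitely many disjoint open subsets of $U$ that are homeomorphic to $\R^n$. Since $n\neq4$, each of them is diffeomorphic to $\R^n$; see \cite{Mun,St}. The part of $C$ inside it is compact, and so it lies in the interior of a smooth ball.
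\end{proof}

Our construction of quasiconformal maps uses a scale invariant form of this covering property.

\begin{definition}\label{ut}
A nonempty closed set $E\subset\R^n$ is \emph{uniformly tame} if there are an integer $b\ge2$ and finitely many orientation preserving smooth embeddings $\psi_j:\B_2\to\R^n$ with the following property. For each $k\in\Z$ there is a family of maps of the form $\psi=y+b^{-k}\psi_j$, with $y\in\R^n$, such that the sets $\psi(\B_2)$ are pairwise disjoint, the sets $\psi(\B_1)$ cover $E$, and each $\psi(\B_1)$ meets $E$.
\end{definition}

A smooth ball that contains a given compact set in its interior can always be parametrized by an orientation preserving $\psi$ so that this set lies in $\psi(\inte\B_1)$.

\section{Implications of the Jacobian condition}\label{s:necessity}

\begin{lemma}\label{holder}
Let $\alpha>0$, and let $f$ be quasiconformal with $J_f$ comparable to $w_{\alpha,E}$. Then
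\begin{equation}\label{eq:holder}
|f(x)-f(y)|\le C|x-y|^{1+\alpha/n},\qquad x\in E,\ y\in\R^n.
\end{equation}
If $E$ is porous, the reverse inequality also holds, with another constant.
\end{lemma}

\begin{proof}
For $x\in E$ we have $\int_{B(x,r)}w_{\alpha,E}\le Cr^{n+\alpha}$, and the two sides are comparable if $E$ is porous. Now apply (Q1).
\end{proof}

\begin{lemma}\label{necessity}
In Theorem \ref{char}, statement {\rm(B)} implies {\rm(C)}.
\end{lemma}

\begin{proof}
Let $f$ be as in Lemma \ref{holder}, and let $F$ be the limit of $(E-x_k)/r_k$. By that lemma and (Q1), (Q2), a subsequence of the maps
\[
y\mapsto r_k^{-1-\alpha/n}\big(f(x_k+r_ky)-f(x_k)\big)
\]
converges to a quasiconformal map $f_\infty$, which satisfies \eqref{eq:holder} for $x,y\in F$. Being porous, $F$ has $\Hm^n(F)=0$. Since $1+\alpha/n\ge n$, it follows that $\Hm^1(f_\infty(F))=0$. Thus $f_\infty(F)$ is totally disconnected, and it is negligible for discs by Lemma \ref{null}. The same is then true of $F$.
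\end{proof}

\section{Proof of Theorem \ref{char}}\label{s:construction}

\subsection{From weak tangents to uniform tameness}

\begin{lemma}\label{compactness}
If $n\neq4$ and $E$ satisfies {\rm(C)}, then $E$ is uniformly tame.
\end{lemma}

\begin{proof}
First, $E$ is uniformly disconnected. Otherwise there are $r_k$-chains in $E$ with diameters $R_k$ and $R_k/r_k\to\infty$. After translating them and dividing by $R_k$, a subsequence converges to a continuum of diameter one inside a weak tangent, contrary to (C).

For $r>0$, split $E$ into \emph{$r$-clusters}, two points being in the same cluster when an $r$-chain in $E$ joins them. Clusters are compact, have diameter at most $\Lambda r$, and lie at distance at least $r$ from each other. Consider the sets $(C-x)/r$, where $r>0$, $C$ is an $r$-cluster and $x\in C$. Their closure $\mathcal C$ in the Hausdorff distance is compact, and every member of $\mathcal C$ is contained in a weak tangent of $E$.

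By Proposition \ref{taming}, each $C_0\in\mathcal C$ is covered by finitely many sets $\psi(\inte\B_1)$, where the balls $\psi(\B_2)$ are disjoint and lie in the $\frac14$-neighborhood of $C_0$. These sets also cover every $C_1\in\mathcal C$ sufficiently close to $C_0$, and the balls lie in the open $\frac12$-neighborhood of $C_1$. By compactness, finitely many embeddings serve for all of $\mathcal C$. We scale back with $r=2^{-k}$ and discard the maps for which $\psi(\B_1)$ misses $E$. Balls coming from different clusters are disjoint, and so Definition \ref{ut} holds with $b=2$.
\end{proof}

\subsection{Straightening a compact family of embeddings}

\begin{lemma}\label{straight}
Let $\mathcal E$ be a family of orientation preserving smooth embeddings $e:\B_2\to\R^n$ with $e(0)=0$, compact in the $C^1$ topology. There is $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0]$ there is $M\ge1$ with the following property. For each $e\in\mathcal E$ there is a smooth embedding $\tilde e:\B_2\to\R^n$ that agrees with $e$ near $\partial\B_2$, satisfies $\tilde e(x)=\lambda x$ on $\B_{3/2}$, and whose derivative has all its singular values in $[M^{-1},M]$.
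\end{lemma}

\begin{proof}
Fix $e_0\in\mathcal E$. For small $\lambda_1>0$, the map $x\mapsto e_0^{-1}(\lambda_1x)$ is an orientation preserving embedding of $\B_{7/4}$ into $\inte\B_2$. By the disc theorem \cite{Pa}, it extends to a diffeomorphism $\varphi$ of $\B_2$ that is the identity near the boundary. Let $\chi$ be a smooth cutoff function that equals $1$ on $\B_{3/2}$ and is supported in $\B_{7/4}$. For all $e$ in a $C^1$ neighborhood of $e_0$, the map
\[
x\mapsto(1-\chi(x))\,e(\varphi(x))+\chi(x)\lambda_1x
\]
is $C^1$ close to $e_0\circ\varphi$, and so it is an embedding with uniform bounds. It has the required properties for $\lambda=\lambda_1$. For $\lambda<\lambda_1$, we precompose it with a radial diffeomorphism of $\B_2$ that is the identity near the boundary and equals $(\lambda/\lambda_1)x$ on $\B_{3/2}$. Finitely many of these neighborhoods cover $\mathcal E$.
\end{proof}

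\subsection{The quasiconformal map}
The following theorem is valid for $n=4$ as well.

\begin{theorem}\label{sufficiency}
If $E\subset\R^n$ is uniformly tame, then $w_{\alpha,E}$ is a quasiconformal Jacobian for every $\alpha>0$.
\end{theorem}

\begin{proof}
Let $b$ and $\psi_j$ be as in Definition \ref{ut}. Choose $c\in(0,1)$ so that, for every $j$, the diameter of $\psi_j(\B_2)$ is at most $1/c$, and the distance from $\psi_j(\B_t)$ to the complement of $\psi_j(\B_{t+1/2})$ is at least $c$ for $t=1$ and $t=3/2$. Let $\mathcal E$ consist of the maps $\psi_j-\psi_j(0)$, of the maps
\[
x\mapsto\rho^{-1}\Big[\psi_i^{-1}\big(y+\rho(\psi_j(x)-\psi_j(0))\big)-\psi_i^{-1}(y)\Big],\qquad y\in\psi_i(\B_{3/2}),\quad0<\rho\le c^2/2,
\]
and of their limits $D\psi_i^{-1}(y)(\psi_j-\psi_j(0))$ as $\rho\to0$. This is a compact family of embeddings, and we take $\lambda_0$ from Lemma \ref{straight}. Now fix a negative integer power $\rho$ of $b$ so small that $\rho\le c^2/2$ and $\lambda:=\rho^{\alpha/n}\le\lambda_0$. Set $r_k=\rho^k$ and $s_k=(\rho\lambda)^k$.

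Let $\mathcal B_k$ be the family from Definition \ref{ut} at the scale $r_k$, and let $U_k$ be the union of the balls $\psi(\B_2)$ with $\psi\in\mathcal B_k$. These balls form a locally finite family, and
\begin{equation}\label{levels}
\dist(x,E)\le r_k/c\quad\text{for }x\in U_k,\qquad\dist(x,E)\ge cr_k\quad\text{for }x\notin U_k.
\end{equation}
For $\psi\in\mathcal B_{k+1}$, the ball $\psi(\B_2)$ meets $E$ and has diameter less than $cr_k$. Hence it is contained in $\psi'(\B_{3/2})$ for a unique $\psi'\in\mathcal B_k$, and $\psi'^{-1}\circ\psi$ equals $\rho e$ plus a constant, for some $e\in\mathcal E$.

Fix $\ell\ge1$. We construct diffeomorphisms $f_k$ of $\R^n$, for $-\ell\le k\le\ell$, such that
\begin{equation}\label{induction}
f_k(\psi(x))=\text{const}+s_kx,\qquad x\in\B_{3/2},\ \psi\in\mathcal B_k.
\end{equation}
We start from $f_{-\ell-1}(x)=\lambda^{-\ell-1}x$. Suppose that $f_k$ has been constructed, and let $\psi\in\mathcal B_{k+1}$. Then $f_k\circ\psi=\text{const}+s_k\rho\,e$ for some $e\in\mathcal E$. This follows from \eqref{induction} if $k\ge-\ell$, and it holds with $e=\psi_j-\psi_j(0)$ if $k=-\ell-1$. We define $f_{k+1}$ on $\psi(\B_2)$ by replacing $e$ with the map $\tilde e$ from Lemma \ref{straight}, and we set $f_{k+1}=f_k$ outside $U_{k+1}$. Since $e$ and $\tilde e$ agree near $\partial\B_2$, they have the same image, and $f_{k+1}$ is a diffeomorphism. It satisfies \eqref{induction} because $s_k\rho\lambda=s_{k+1}$.

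On $U_{k+1}$, the singular values of $Df_{k+1}$ are comparable to $s_k\rho/r_{k+1}=r_k^{\alpha/n}$, with constants independent of $k$ and $\ell$. In view of \eqref{levels}, all the singular values of $Df_\ell(x)$ are comparable to
\[
\big(\min\{r_{-\ell},\max\{r_\ell,\dist(x,E)\}\}\big)^{\alpha/n},\qquad x\in\R^n,
\]
uniformly in $\ell$. So the maps $f_\ell-f_\ell(0)$ are $K$-quasiconformal for a fixed $K$. The set $E$ has empty interior, and hence (Q2) applies as $\ell\to\infty$. We obtain a quasiconformal map $f$ such that $\int_BJ_f$ is comparable to $\int_Bw_{\alpha,E}$ for all balls $B$. The Lebesgue differentiation theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Clearly (A) implies (B), and (B) implies (C) by Lemma \ref{necessity}. Lemma \ref{compactness} and Theorem \ref{sufficiency} show that (C) implies (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
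The weak tangents of $E$ are uniformly disconnected, and their Hausdorff dimension is at most $\dim_AE<n-2$. Thus (C) holds by Lemma \ref{null}, and we apply Lemma \ref{compactness} and Theorem \ref{sufficiency}.
\end{proof}

\section{Tubes and a key subdivision property}\label{s:tubes}

From now on $n\ge4$, and $\Gamma_0$ is a fixed finitely presented group.

\subsection{An auxiliary group}\label{ss:group}
We write $[g,h]=ghg^{-1}h^{-1}$. Let $\Gamma=\Gamma_0*\langle g_1\rangle$ be the free product with an infinite cyclic group. It is generated by $g_1$ and the products $\gamma g_1$, where $\gamma$ runs through the generators of $\Gamma_0$. This gives a presentation
\[
\Gamma=\langle g_1,\dots,g_p\mid R_1,\dots,R_q\rangle
\]
in which every generator has infinite order.

Next we form $\Gamma*\langle m\rangle$, and amalgamate it with the free group on $m_1,m_2$ by identifying $m$ with $[m_1,m_2]$. Finally, we take HNN extensions that conjugate $m$ to each of $g_1,\dots,g_p,m_1,m_2$. All the identified subgroups are infinite cyclic, so that the resulting finitely presented group $Q$ contains $\Gamma*\langle m\rangle$; see \cite[Chapter IV]{LS}. In $Q$,
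\begin{equation}\label{Q}
m=[m_1,m_2],\qquad\text{and $g_1,\dots,g_p,m_1,m_2$ are conjugate to $m$.}
\end{equation}
Let $BQ$ be an aspherical complex with fundamental group $Q$.

\subsection{Links and tubes}
A \emph{link} is a compact smooth submanifold $\Sigma\subset\R^n$ of dimension $n-2$, without boundary and possibly disconnected, together with a \emph{framing}, that is, a smooth orthonormal frame $(\nu_1,\nu_2)$ of its normal bundle. For small $\delta>0$, the map $(x,\zeta)\mapsto x+\delta(\zeta_1\nu_1+\zeta_2\nu_2)$ identifies $\Sigma\times\D$ with the closed $\delta$-neighborhood of $\Sigma$. We call this neighborhood the \emph{$\delta$-tube} of $\Sigma$. More generally, a \emph{tube} is a finite disjoint union of images of such neighborhoods under diffeomorphisms of $\R^n$. A tube $T\cong\Sigma\times\D$ has a \emph{core} $\Sigma\times\{0\}$, \emph{meridian discs} $\{x\}\times\D$, \emph{meridians} $\{x\}\times\partial\D$, and a projection $\theta:\partial T\to\partial\D$.

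\begin{definition}\label{succ}
Let $g\in Q$. A continuous map $\partial T\to BQ$ has \emph{type $g$} if it is homotopic to $\gamma\circ\theta$, where $\gamma$ is a loop representing $g$. For tubes $T'\subset\inte T$, we write $T\succ_gT'$ if there is a continuous map $T\setminus\inte T'\to BQ$ that has type $g$ on $\partial T$ and type $m$ on $\partial T'$.
\end{definition}

The type depends only on the conjugacy class of $g$ and on the homotopy class of $\theta$. Since $BQ$ is aspherical, the relation $T\succ_gT'$ amounts to the existence of homomorphisms from the fundamental groups of the components of $T\setminus\inte T'$ to $Q$, whose restrictions to the boundary components are prescribed up to conjugation. The relation is preserved if $T'$ is moved by an isotopy inside $T$. We have $T\succ_mT'$ when $T'$ is a thinner tube with the same framed core. Also, maps of the same type can be glued after a homotopy, and so
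\begin{equation}\label{trans}
T\succ_gT'\quad\text{and}\quad T'\succ_mT''\qquad\Longrightarrow\qquad T\succ_gT''.
\end{equation}

\subsection{Cutting a link}
Fix a \emph{clasp} $\Theta=\Theta_-\cup\Theta_+$ in $\R\times\frac12\D$, whose points we write as $(s,\zeta)$. Here $\Theta_-\subset\{s<1\}$ and $\Theta_+\subset\{s>-1\}$ are disjoint smooth U-shaped curves, which come from $s=-\infty$ and $s=+\infty$ respectively and hook each other once. In the region $|s|\ge1$ they consist of half-lines parallel to the $s$-axis.

The Wirtinger presentation of the diagram with two crossings shows that the fundamental group of $(\R\times\D)\setminus\Theta$ is free on a meridian of $\Theta_-$ and a meridian of $\Theta_+$. With suitable orientations, the circle $\{0\}\times\partial\D$ is conjugate to their commutator. Sending these meridians to $m_1$ and $m_2$, we obtain a map
\[
\Phi:(\R\times\D)\setminus\Theta\to BQ.
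\]
We frame $\Theta$ according to these orientations, and independently of $s$ in the region $|s|\ge1$.

\begin{lemma}\label{cut}
Let $T=\Sigma\times\D$ be a tube, and let $h:\Sigma\to\R$ be smooth, with $dh\neq0$ on $\{|h|\le1\}$. Then
\[
\Sigma_h=\{(x,\zeta)\in\Sigma\times\D:(h(x),\zeta)\in\Theta\},
\]
with the framing pulled back from $\Theta$, is a link, and every sufficiently thin tube $T'$ of $\Sigma_h$ satisfies $T\succ_mT'$. Each component of $\Sigma_h$ lies over $\{h<1\}$ or over $\{h>-1\}$.
\end{lemma}

\begin{proof}
The map $H(x,\zeta)=(h(x),\zeta)$ is transverse to $\Theta$. Indeed, it is a submersion where $|h|\le1$, and elsewhere the $\zeta$-directions are transverse to $\Theta$. So $\Sigma_h=H^{-1}(\Theta)$ is a link, and each of its components lies in $H^{-1}(\Theta_-)$ or in $H^{-1}(\Theta_+)$.

On $\partial T$, the map $\Phi\circ H$ has type $[m_1,m_2]=m$. The curves $\Theta_\pm$ are contractible, and so in a punctured neighborhood of each of them $\Phi$ factors, up to homotopy, through the angle of the framing. Hence $\Phi\circ H$ has type $m_1$ or $m_2$ on each component of $\partial T'$. By \eqref{Q}, this is type $m$.
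\end{proof}

We need to perform such cuts with uniform control. For $k\ge n$ and $\Lambda\ge2$, let $\Lk(k,\Lambda)$ be the class of links $\Sigma$ with the following property. For every $x\in\Sigma$, inside $B(x,1/\Lambda)$ the set $\Sigma$ coincides with the graph of a map from its tangent space at $x$ to its normal space. Moreover, this map and the framing, in these coordinates, have all their derivatives of order at most $k$ bounded by $\Lambda$.

There is $\delta(\Lambda)\in(0,\frac1{10}]$ such that every member of the class has a $\delta$-tube for $\delta\le\delta(\Lambda)$. By the Arzel\`a--Ascoli theorem, every sequence in $\Lk(k,\Lambda)$ has a subsequence that converges in $C^{k-1}$ on compact sets, together with the framings, to a properly embedded submanifold, possibly empty.

\begin{lemma}\label{uniformcut}
Let $k>n$, $\Lambda\ge2$ and $0<\delta\le\delta(\Lambda)$. There is $\Lambda'=\Lambda'(n,k,\Lambda,\delta)$ with the following property. Let $\Sigma\in\Lk(k,\Lambda)$, let $T$ be its $\delta$-tube, and let $X\subset\R^n$ be a finite set whose points are at mutual distance at least $10$. Then there is a link $\Sigma'\in\Lk(k-1,\Lambda')$ in the $\delta/2$-tube of $\Sigma$ such that $T\succ_mT'$ for all thin tubes $T'$ of $\Sigma'$, and such that every component of $\Sigma'$ that meets $\bigcup_{x\in X}B(x,2)$ has diameter at most $8$.
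\end{lemma}

\begin{proof}
We claim that there is $\eta=\eta(n,k,\Lambda)\in(0,\frac1{10})$ such that, for every $\Sigma\in\Lk(k,\Lambda)$ and $x\in\R^n$, some radius $R_x\in[\frac52,3]$ satisfies
\begin{equation}\label{sard}
\big|\nabla_\Sigma|y-x|\big|\ge\eta\qquad\text{whenever }y\in\Sigma\text{ and }\big||y-x|-R_x\big|\le\eta.
\end{equation}
Suppose not, and take links for which this fails with $x=0$ and $\eta\to0$. A subsequence converges to a $C^{k-1}$ submanifold. By Sard's theorem, the restriction of $|y|$ to the limit has a regular value $R\in[\frac52,3]$. Then \eqref{sard} holds with this radius for the late terms of the subsequence, which is a contradiction.

Fix a smooth nondecreasing function $\chi:\R\to[-2,2]$ with $\chi(t)=t$ on $[-1,1]$ and $\chi(t)=\pm2$ for $\pm t\ge3$. For $y\in\Sigma$, set
\[
h(y)=\chi\big((|y-x|-R_x)/\eta\big)\qquad\text{if }y\in B(x,4),\ x\in X,
\]
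and $h(y)=2$ otherwise. Then $h$ is smooth, its derivatives of order at most $k$ are uniformly bounded, and $|\nabla_\Sigma h|\ge1$ on $\{|h|\le1\}$.

Let $\Sigma'=\Sigma_h$, formed in the $\delta$-tube. The coordinates of this tube have uniform $C^k$ bounds, and the transversality in Lemma \ref{cut} is uniform. The implicit function theorem therefore gives $\Sigma'\in\Lk(k-1,\Lambda')$. One derivative is lost in passing to the normal framing. The components of $\Sigma'$ over $\{h>-1\}$ miss all the balls $B(x,2)$, and each component over $\{h<1\}$ lies in a single ball $B(x,4)$.
\end{proof}

\subsection{Subdivision into finitely many shapes}
Below, semialgebraic sets are always defined over the real algebraic numbers, so that they have finite descriptions.

\begin{proposition}\label{subdivision}
There are connected semialgebraic tubes $T_1,\dots,T_N\subset\R^n$, depending only on $n$, with the following property. For every tube $T$ there is $C>0$ such that, for all sufficiently large integers $b$, there are finite sets $D_1,\dots,D_N\subset\Z^n$ for which:
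\begin{enumerate}[label=\normalfont{(\roman*)}]
\item the tubes $(T_j+d)/b$, with $1\le j\le N$ and $d\in D_j$, are pairwise disjoint subsets of $\inte T$;
\item their number is at least $1$ and at most $Cb^{n-2}$;
\item their union $T'$ satisfies $T\succ_mT'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=M(n)$ be such that every $1$-separated subset of $\R^n$ is the union of $M$ sets that are $10$-separated. Put $k_i=n+M+1-i$, $\Lambda_0=2$ and $\delta_0=\delta(2)$. For $0\le i<M$, define
\[
\Lambda_{i+1}=\Lambda'(n,k_i,\Lambda_i,\delta_i),\qquad\delta_{i+1}=\min\{\delta_i/4,\ \delta(\Lambda_{i+1})\}.
\]
All these numbers depend only on $n$.

\smallskip

\textbf{Step 1.} \emph{The shapes.} The connected members of $\Lk(k_M,\Lambda_M)$ contained in $B(0,10+\sqrt n)$ form a precompact family in the $C^2$ topology, framings included. Two links that are sufficiently close in this topology are normal graphs over each other, with nearly equal framings. Hence there is a finite list $\Sigma_1,\dots,\Sigma_N$ such that every member of the family can be moved onto some $\Sigma_j$ by an isotopy supported in its $\delta_M/2$-tube, which preserves the framing up to homotopy. Let $T_j$ be the $\delta_M/4$-tube of $\Sigma_j$. By polynomial approximation of a defining function, we make $T_j$ semialgebraic with an arbitrarily small isotopy.

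\smallskip

\textbf{Step 2.} \emph{The cuts.} Let $\Sigma$ be the framed core of $T$, and put $\Sigma^0=b\Sigma$. As $b\to\infty$, this link becomes flat at unit scale and its framing becomes locally constant. So for large $b$ we have $\Sigma^0\in\Lk(k_0,2)$, the $\delta_0$-tube $T^0$ of $\Sigma^0$ lies in the interior of $bT$, and $bT\succ_mT^0$.

Choose a maximal $1$-separated subset of $\Sigma^0$, and split it into $10$-separated sets $X_1,\dots,X_M$. Applying Lemma \ref{uniformcut} with $X_1,\dots,X_M$ in turn, we obtain links $\Sigma^i\in\Lk(k_i,\Lambda_i)$, whose $\delta_i$-tubes $T^i$ satisfy
\[
bT\succ_mT^0\succ_mT^1\succ_m\dots\succ_mT^M.
\]

Let $Z$ be a component of $\Sigma^M$, and let $y\in Z$. Since $y\in T^0$, there are $i$ and $x\in X_i$ with $|y-x|\le1+\frac1{10}$. The connected set $Z$ lies in the $\delta_i$-tube of a single component of $\Sigma^i$. That component meets $B(x,2)$, and so its diameter is at most $8$. Therefore $\diam Z\le9$.

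\smallskip

\textbf{Step 3.} \emph{Conclusion.} For each component $Z$ of $\Sigma^M$ there is $d\in\Z^n$ such that $Z-d$ belongs to the family of Step 1. So for some $j$, the tube $T_j+d$ lies in the interior of the $\delta_M$-tube of $Z$, and there it is isotopic to a thin tube of $Z$. These tubes are pairwise disjoint. We divide by $b$, and obtain (i), as well as (iii) by \eqref{trans}.

The components of $T^M$ are disjoint, and each contains a ball of radius $\delta_M$. They all lie in $T^0$, whose volume is at most $Cb^{n-2}$. This gives the upper bound in (ii). Finally, $T'$ is nonempty by (iii), because $m\neq1$ and the meridians of $T$ are contractible in $T$.
\end{proof}

\section{A tube that detects the word problem}\label{s:word}

\subsection{Handles}
Let $L$ be a link in the interior of a connected tube $T$. A \emph{handle} is an embedding of $\D^{n-2}\times[0,1]$ in $\inte T$, where $\D^{n-2}$ is the closed unit ball of $\R^{n-2}$, whose image $H$ meets $L$ exactly in the two end discs. We \emph{attach} it by replacing these discs with $\partial\D^{n-2}\times[0,1]$ and rounding the corners. We only use handles compatible with a given orientation of $L$. Let us recall two standard facts; compare \cite{Bo,Si}.

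\begin{enumerate}[label=(H\arabic*)]
\item Attaching a handle adds exactly one relation to $\pi_1(T\setminus L)$. It identifies the meridians of $L$ at the two ends, transported along the core of the handle.
\item If two handles agree near their ends, and their cores are homotopic relative to the ends in $T\setminus L$, then the resulting submanifolds are isotopic in $T$.
\end{enumerate}

For (H1), removing $H$ from $T\setminus L$ has the same effect as removing an arc, and this does not change the fundamental group since $n\ge4$. Putting back the interior of $H$ adds one generator, the meridian of $\partial\D^{n-2}\times[0,1]$. Putting back the two open end discs identifies this generator with the meridians at the two ends.

For (H2), homotopic arcs are isotopic in dimension at least four. A thin handle along a given arc is determined by its unit normal along the arc. This normal is a path in $S^{n-2}$ with prescribed endpoints, and $S^{n-2}$ is simply connected.

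\subsection{The construction}
For a word $u$ in the generators of $\Gamma_0$, rewritten in terms of $g_1,\dots,g_p$, put
\[
v_u=[u,g_1],\qquad c_u=[v_u,m]\in\Gamma*\langle m\rangle\subset Q.
\]
If $u\neq1$ in $\Gamma_0$, the normal form in free products shows that $v_u\neq1$ in $\Gamma$, and then that
\begin{equation}\label{order}
c_u\ \text{ has infinite order in }Q.
\end{equation}

\begin{lemma}\label{word}
Let $T=\Sigma\times\D$ be a connected semialgebraic tube. There is an algorithm that assigns to each word $u$ a compact semialgebraic set $S_u\subset\inte T$ with the following properties.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item If $u=1$ in $\Gamma_0$, some diffeomorphism of $T$, equal to the identity near $\partial T$, moves $S_u$ off a meridian disc.
\item For every $u$, there is a tube $T_u\subset\inte S_u$ with $T\succ_{c_u}T_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
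\textbf{Step 1.} \emph{The part that does not depend on $u$.} Consider the two sheets $\Sigma_\pm=\Sigma\times\{(\pm\frac12,0)\}$, with opposite orientations. Fix $x_0\in\Sigma$, and let $\sigma$ be the segment of $\{x_0\}\times\D$ that joins the sheets. Its midpoint will be our base point.

In a small ball of $\inte T$, disjoint from the sheets and from $\{x_0\}\times\D$, take a trivial link of $p$ spheres. Its group is free on the meridians, which we call $g_1,\dots,g_p$. For each $i$ and $j$, attach to the $i$-th sphere a handle inside this ball whose core represents $R_j$. By (H1), the complement in the ball of the resulting submanifold $K$ has fundamental group
\[
G=\langle g_1,\dots,g_p\mid[g_i,R_j]=1\text{ for all }i,j\rangle.
\]
Let $L=\Sigma_+\cup\Sigma_-\cup K$. By van Kampen's theorem,
\[
\pi_1(T\setminus L)=\big(\pi_1(\Sigma)\times F(a_+,a_-)\big)*G,
\]
where $F(a_+,a_-)$ is the free group on meridians $a_\pm$ of the sheets. We orient them so that the meridian of $T$ is $\mu=a_+a_-^{-1}$.

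\smallskip

\textbf{Step 2.} \emph{The last handle.} Let the \emph{straight handle} be the part of $\Sigma\times[-\frac12,\frac12]\times\{0\}$ that lies over a small ball of $\Sigma$ centered at $x_0$. Its core is $\sigma$, and the relation that it imposes is $a_+=a_-$. Take instead a handle with the same ends whose core follows $\sigma$ to the base point, traverses a loop representing $v_u\in G$, and then continues along $\sigma$. Attach it to $L$, and call the result $L_u$. By (H1), the group $\pi_1(T\setminus L_u)$ is obtained from $\pi_1(T\setminus L)$ by adding the relation
\[
a_+=v_u\,a_-\,v_u^{-1}.
\]
We let $S_u$ be a thin closed tubular neighborhood of $L_u$.

\smallskip

\textbf{Step 3.} \emph{Proof of {\rm(a)}.} Suppose that $u=1$ in $\Gamma_0$. Then $u$ is a product of conjugates of the words $R_j^{\pm1}$, which are central in $G$. Hence $v_u=[u,g_1]=1$ in $G$. By (H2), $L_u$ is isotopic to the submanifold obtained by attaching the straight handle, and the latter misses $\{x_0\}\times\D$. Shrinking $S_u$ towards $L_u$ and extending the isotopy to $T$, we get (a).

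\smallskip

\textbf{Step 4.} \emph{Proof of {\rm(b)}.} Define a homomorphism $\rho:\pi_1(T\setminus L_u)\to\Gamma*\langle m\rangle\subset Q$ by sending $\pi_1(\Sigma)$ to $1$, mapping $G$ onto $\Gamma$ in the natural way, and setting
\[
\rho(a_-)=m,\qquad\rho(a_+)=v_umv_u^{-1}.
\]
Then $\rho(\mu)=c_u$, and so the corresponding map to $BQ$ has type $c_u$ on $\partial T$.

Let $Z$ be a component of $L_u$. The fundamental group of the boundary of a thin tubular neighborhood of $Z$ is generated by the meridian and by push-offs of generators of $\pi_1(Z)$. If $Z$ is the connected sum of the two sheets, these generators are loops in the punctured sheets, and $\rho$ kills their horizontal push-offs. If $Z$ is the $i$-th component of $K$, the generators are loops in the punctured sphere, whose push-offs are trivial, and loops over the handles. The push-offs of the latter have the form $g_i^kR_jg_i^l$, and $\rho$ maps them to powers of $g_i$.

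In both cases, the image of the boundary group under $\rho$ is the infinite cyclic group generated by the image of the meridian. By \eqref{Q}, this generator is conjugate to $m$. We thus have a homomorphism from the boundary group to $\Z$ that sends the meridian to $1$. It is induced by a map to the circle that has degree one on each meridian. Such a map is homotopic to a trivialization of the normal circle bundle, that is, to the projection $\theta$ of a framing of $Z$. With these framings, a thin tube $T_u$ of $L_u$ satisfies $T\succ_{c_u}T_u$.

\smallskip

\textbf{Step 5.} \emph{Effectivity.} The link $L$, the ends of the handle with their rounded corners, and loops representing $g_1,\dots,g_p$ do not depend on $u$. After a small isotopy we may take these objects to be semialgebraic and of class $C^3$, with piecewise polynomial ends, and we build them into the algorithm.

The rest of the handle is required only to be embedded, to match the ends, to avoid a fixed compact set, and to have its core in a prescribed homotopy class. By approximation, some piecewise polynomial $C^3$ map with algebraic coefficients has these properties. We list all such maps. The first three conditions are decidable by the Tarski--Seidenberg theorem \cite{BPR}, and the last one, when it holds, is confirmed by a finite search for a semialgebraic homotopy. Running these tests in parallel, we find $L_u$.

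By Tarski--Seidenberg again, we find a rational $\delta>0$ smaller than the reach of $L_u$ and than its distance to $\partial T$. We let $S_u$ be the closed $\delta$-neighborhood of $L_u$. The finite regularity is harmless in (a) and (b), since $L_u$ and the diffeomorphisms involved can be approximated by smooth ones.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{dichotomy}}\label{s:proof}

\subsection{The digit system}
Let $T_1,\dots,T_N$ be the tubes from Proposition \ref{subdivision}. Given $u$, let $S_{i,u}\subset\inte T_i$ be the sets produced by Lemma \ref{word}. For a digit system $(b,(D_{ij}))$, we call the tubes $(T_j+d)/b$, with $1\le j\le N$ and $d\in D_{ij}$, the \emph{pieces} of $T_i$, and we denote their union by $T_i'$. We look for a system such that, for every $i$:
\begin{enumerate}[label=(\arabic*)]
\item the pieces of $T_i$ are pairwise disjoint subsets of $S_{i,u}$, and each of them has its convex hull in $\inte T_i$;
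\item the number of pieces is at least $1$ and at most $b^{n-2+\varepsilon}$;
\item $T_i\succ_{c_u}T_i'$.
\end{enumerate}

Such a system exists. Indeed, apply Proposition \ref{subdivision} to the $N$ tubes given by Lemma \ref{word}(b), with one large $b$ for all of them. Then (3) follows from \eqref{trans}. Condition (2) holds for large $b$, and so does the condition on convex hulls, because the pieces have diameter $O(1/b)$ and $S_{i,u}$ is a compact subset of $\inte T_i$.

Moreover, such a system can be found by an algorithm. Condition (2) is decidable, and so is (1) by Tarski--Seidenberg. As for (3), we can effectively triangulate the connected semialgebraic set $T_i\setminus\inte T_i'$ together with its boundary; see \cite{BPR}. This yields finite presentations of its fundamental group and of those of its boundary components, as well as the homomorphisms between them. The classes of the projections $\theta$ of $T_1,\dots,T_N$ are fixed finite data. A witness for (3) then consists of words in $Q$ for the images of the generators and for the conjugating elements, subject to finitely many equalities in $Q$. True equalities in a finitely presented group can be enumerated. So we search through all digit systems and all witnesses in parallel, and output the first system that is confirmed.

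\smallskip

Iterating the passage from a tube to its pieces, we obtain inside $T_i$ the \emph{pieces of level $k$}. They are pairwise disjoint sets of the form $(T_j+d)/b^k$ with $d\in\Z^n$, and we denote their union by $T_i^{(k)}$. The solution of \eqref{digit} is
\[
E_i=\bigcap_{k\ge1}T_i^{(k)}\subset S_{i,u}.
\]
In particular, the system is separated, and $E_i$ is totally disconnected. The set $E_u:=E_1$ is covered by at most $b^{(n-2+\varepsilon)k}$ sets of diameter $O(b^{-k})$, and so its Hausdorff dimension is at most $n-2+\varepsilon$.

\subsection{The case $u\ne1$}
By \eqref{order}, both $c_u$ and $m$ have infinite order in $Q$. Hence $Q$ embeds in the HNN extension
\[
Q_u=\langle Q,t\mid tc_ut^{-1}=m\rangle,
\]
in which $c_u$ is conjugate to $m\neq1$. Composing the maps from (3) with $BQ\to BQ_u$, we get maps $T_i\setminus\inte T_i'\to BQ_u$ that have type $m$ on all the boundary components. Their rescaled copies can be glued as in \eqref{trans}. For every $k$, this gives a map
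\[
T_1\setminus\inte T_1^{(k)}\to BQ_u
\]
of type $m$ on $\partial T_1$. A compact subset of $T_1\setminus E_u$ misses $T_1^{(k)}$ for large $k$. Therefore a meridian of $T_1$ is not contractible in $T_1\setminus E_u$.

It follows that $E_u$ is not negligible for discs. Otherwise we could take a meridian disc of $T_1$, remove a thin collar of its boundary that misses $E_u$, and approximate the rest by a disc in $T_1\setminus E_u$. This would contract the meridian.

Now let $\alpha>n\varepsilon/(n-2)$, and suppose that $J_f$ is comparable to $w_{\alpha,E_u}$ for a quasiconformal map $f$. By Lemma \ref{holder}, the Hausdorff dimension of $f(E_u)$ is at most
\[
\frac{n-2+\varepsilon}{1+\alpha/n}<n-2.
\]
By Lemma \ref{null}, $f(E_u)$ is negligible for discs, and hence so is $E_u$. This contradiction proves (ii) of Theorem \ref{dichotomy}.

\subsection{The case $u=1$}

\begin{lemma}\label{balls}
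If $u=1$ in $\Gamma_0$, then each $E_i$ is covered by the interiors of finitely many disjoint smooth balls contained in $\inte T_i$.
\end{lemma}

\begin{proof}
\textbf{Case 1.} $n\ge5$. By Proposition \ref{taming}, it suffices to show that $E_i$ is negligible for discs. Lemma \ref{word}(a) shows that the meridians of $T_j$ are contractible in $T_j\setminus S_{j,u}$. Consequently, the meridians of a piece $P$ of any level are contractible in $P\setminus E_i$.

Let $\varphi:\D\to\R^n$ be continuous, and fix a level $k$. After a small perturbation, $\varphi$ is smooth and meets the cores of the pieces of level $k$ transversally, at finitely many interior points of $\D$. Remove small open discs around these points. On the rest of $\D$, compose $\varphi$ inside each piece $P$ with the radial retraction of $P$ minus its core onto $\partial P$. The new map misses $E_i$. It sends the boundary of each removed disc to a loop in some $\partial P$ that is homotopic to a meridian or to its inverse. We fill this loop in $P\setminus E_i$.

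All these changes take place inside the pieces, whose diameters are $O(b^{-k})$. Since $k$ is arbitrary, $E_i$ is negligible for discs.

\smallskip

\textbf{Case 2.} $n=4$. Let $P\cong\Sigma\times\D$ be a piece of $T_i$ of level one, so that $\Sigma$ is a closed connected surface. By Lemma \ref{word}(a), a compactly supported diffeomorphism of $\inte P$ moves $E_i\cap P$ into $(\Sigma\setminus\{x_0\})\times\inte\D$. The punctured surface retracts onto a finite connected graph $Y_P\subset\Sigma\times\{0\}$. Flowing away from $x_0$ and contracting $\D$, we can then move $E_i\cap P$ into any prescribed neighborhood of $Y_P$, again by a compactly supported diffeomorphism of $\inte P$.

The graphs $Y_P$ are disjoint, and each of them is contractible in $\inte T_i$ by the condition on convex hulls in (1). We claim that their union lies in the interior of a smooth ball $\Delta\subset\inte T_i$. To see this, join the graphs by arcs so as to form a connected graph without new cycles. A regular neighborhood of a maximal tree is a smooth ball. What remains outside it is a finite system of disjoint arcs, each of which is homotopic into the boundary of the ball relative to its endpoints. In dimension four, homotopic systems of arcs are isotopic. So an ambient isotopy moves these arcs into a collar of the ball, and the claim follows.

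There is therefore a compactly supported diffeomorphism of $\inte T_i$ that moves $E_i$ into $\inte\Delta$. The preimage of $\Delta$ under it is the required ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Only (i) remains. Let $u=1$, and parametrize the balls from Lemma \ref{balls}, for $i=1,\dots,N$, as explained after Definition \ref{ut}. For $k\ge0$, their copies inside the disjoint pieces of level $k$ form a family as in Definition \ref{ut}, once we discard those that miss $E_u$. For $k<0$ we use the single map $x\mapsto b^{-k}Rx$, where $E_u\subset\B_R$. Thus $E_u$ is uniformly tame, and Theorem \ref{sufficiency} gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the Novikov--Boone theorem, there is a finitely presented group $\Gamma_0$ for which no algorithm decides whether a given word represents the identity; see \cite{LS}. Choose a rational number $\varepsilon$ with $0<\varepsilon<(n-2)\alpha/n$. By Theorem \ref{dichotomy}, the weight $w_{\alpha,E_u}$ is a quasiconformal Jacobian if and only if $u=1$ in $\Gamma_0$, and the digit system of $E_u$ can be computed from $u$. An algorithm as in Theorem \ref{main} would therefore solve the word problem of $\Gamma_0$.
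\end{proof}

\begin{thebibliography}{99}

\bibitem{ALMV} T. C. Anderson, J. Lehrb\"ack, C. Mudarra, and A. V. V\"ah\"akangas. Weakly porous sets and Muckenhoupt $A_p$ distance functions. \emph{J. Funct. Anal.}, 287:110558, 2024.

\bibitem{BPR} S. Basu, R. Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.

\bibitem{Bing} R. H. Bing. Tame Cantor sets in $E^3$. \emph{Pacific J. Math.}, 11:435--446, 1961.

\bibitem{Bi} C. J. Bishop. An $A_1$ weight not comparable with any quasiconformal Jacobian. \emph{Contemp. Math.}, 432:7--18, 2007.

\bibitem{Bl} W. A. Blankinship. Generalization of a construction of Antoine. \emph{Ann. of Math.}, 53:276--297, 1951.

\bibitem{BHS1} M. Bonk, J. Heinonen, and E. Saksman. The quasiconformal Jacobian problem. \emph{Contemp. Math.}, 355:77--96, 2004.

\bibitem{BHS2} M. Bonk, J. Heinonen, and E. Saksman. Logarithmic potentials, quasiconformal flows, and $Q$-curvature. \emph{Duke Math. J.}, 142:197--239, 2008.

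\bibitem{Bo} J. Boyle. Classifying 1-handles attached to knotted surfaces. \emph{Trans. Amer. Math. Soc.}, 306:475--487, 1988.

\bibitem{DE} R. J. Daverman and R. D. Edwards. Wild Cantor sets as approximations to codimension two manifolds. \emph{Topology Appl.}, 26:207--218, 1987.

\bibitem{DS} G. David and S. Semmes. Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings. In \emph{Analysis and Partial Differential Equations}, pages 101--111. Dekker, 1990.

\bibitem{DILTV} B. Dyda, L. Ihnatsyeva, J. Lehrb\"ack, H. Tuominen, and A. V. V\"ah\"akangas. Muckenhoupt $A_p$-properties of distance functions and applications to Hardy--Sobolev-type inequalities. \emph{Potential Anal.}, 50:83--105, 2019.

\bibitem{Ge} F. W. Gehring. The $L^p$-integrability of the partial derivatives of a quasiconformal mapping. \emph{Acta Math.}, 130:265--277, 1973.

\bibitem{GV} I. G\'omez Vargas. New characterizations of Muckenhoupt $A_p$ distance weights for $p>1$. Preprint, 2025.

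\bibitem{GGS} F. Gonz\'alez-Acu\~na, C. McA. Gordon, and J. Simon. Unsolvable problems about higher-dimensional knots and related groups. \emph{Enseign. Math.}, 56:143--171, 2010.

\bibitem{KM} L. V. Kovalev and D. Maldonado. Mappings with convex potentials and the quasiconformal Jacobian problem. \emph{Illinois J. Math.}, 49:1039--1060, 2005.

\bibitem{KMW} L. V. Kovalev, D. Maldonado, and J.-M. Wu. Doubling measures, monotonicity, and quasiconformality. \emph{Illinois J. Math.}, 51:525--543, 2007.

\bibitem{La} T. J. Laakso. Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$. \emph{Bull. London Math. Soc.}, 34:667--676, 2002.

\bibitem{LS} R. C. Lyndon and P. E. Schupp. \emph{Combinatorial Group Theory}. Springer, 1977.

\bibitem{Mac} P. MacManus. Catching sets with quasicircles. \emph{Rev. Mat. Iberoamericana}, 15:267--277, 1999.

\bibitem{MW} R. D. Mauldin and S. C. Williams. Hausdorff dimension in graph directed constructions. \emph{Trans. Amer. Math. Soc.}, 309:811--829, 1988.

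\bibitem{Mc} D. R. McMillan, Jr. Taming Cantor sets in $E^n$. \emph{Bull. Amer. Math. Soc.}, 70:706--708, 1964.

\bibitem{Mu} C. Mudarra. Weak porosity on metric measure spaces. arXiv preprint, 2023.

\bibitem{Mun} J. Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \emph{Ann. of Math.}, 72:521--554, 1960.

\bibitem{NW} A. Nabutovsky and S. Weinberger. Algorithmic unsolvability of the triviality problem for multidimensional knots. \emph{Comment. Math. Helv.}, 71:426--434, 1996.

\bibitem{Pa} R. S. Palais. Extending diffeomorphisms. \emph{Proc. Amer. Math. Soc.}, 11:274--277, 1960.

\bibitem{PW} P. Pankka and J.-M. Wu. Deformation and quasiregular extension of cubical Alexander maps. arXiv preprint, 2018.

\bibitem{PU} M. Pasquariello and I. Uriarte-Tuero. Medians, oscillations, and distance functions. arXiv:2507.21020, 2025.

\bibitem{Se} S. Semmes. On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights. \emph{Rev. Mat. Iberoamericana}, 12:337--410, 1996.

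\bibitem{Si} J. Simon. Wirtinger approximations and the knot groups of $F^n$ in $S^{n+2}$. \emph{Pacific J. Math.}, 90:177--190, 1980.

\bibitem{St} J. Stallings. The piecewise-linear structure of Euclidean space. \emph{Proc. Cambridge Philos. Soc.}, 58:481--488, 1962.

\bibitem{Va} J. V\"ais\"al\"a. \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}. Lecture Notes in Mathematics 229. Springer, 1971.

\bibitem{Ve} V. Vellis. Uniformization of Cantor sets with bounded geometry. \emph{Conform. Geom. Dyn.}, 25:88--103, 2021.

\end{thebibliography}

\end{document}
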